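\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\E{\mathbf E}\def\P{\mathbf P}\def\R{\mathbf R}\def\F{\mathscr F}
\def\Ind{\mathbf 1}\def\ep{\varepsilon}\def\dd{\mathrm d}\def\tO{\widetilde O}
\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\Cum}{Cum}
\DeclareMathOperator{\osc}{osc}

\title{Branching Brownian motion with selection:\\ speed, cumulants and genealogy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the predictions of Brunet, Derrida, Mueller and Munier for branching Brownian motion with selection of the $N$ right-most particles. We determine the asymptotic speed up to an error $o(\log^{-3}N)$, including the $\log\log N$ correction and the constant which follows it. We show that for $n\ge2$ the $n$-th cumulant of the position grows at a rate equivalent to $\pi^2n!\zeta(n)/\log^3N$. On the time scale $\log^3N$, and from arbitrary initial configurations, the increments of the front converge to those of a L\'evy process and the genealogy converges to the Bolthausen--Sznitman coalescent.

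\medskip\noindent\textbf{Keywords.} Branching Brownian motion, Brunet--Derrida particle system, Bolthausen--Sznitman coalescent.
\end{abstract}

\section{Introduction}

Let $q$ be a law on $\{2,3,\dots\}$ with finite second moment and generating function $f$. In the $N$-BBM, $N$ particles move as independent standard Brownian motions, and each of them is replaced at rate $\beta q(k)$ by $k$ children. After every branching, only the $N$ right-most particles are kept. We take $\beta=1/(2\sum_k(k-1)q(k))$, so that the speed without selection is $1$.\footnote{Other rates reduce to this one by scaling, and a mass $q(1)$ would have no effect. Unlike \cite{M11,M16} we exclude $q(0)>0$, in which case the $N$-BBM dies out and has no speed.} Let $M_t$ be the position of the left-most particle. Brunet, Derrida, Mueller and Munier \cite{BDMM06,BDMM07} predicted the speed of $M_t$, the growth rate of its cumulants, and the genealogy of the particles.

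Maillard \cite{M11} replaced the selection by a random absorbing barrier, and proved that this barrier converges on the time scale $\log^3N$ to a L\'evy process. In \cite{M16} he obtained the same limit for the $N$-BBM itself, started from independent particles with one particular density. As he points out there, this leaves open longer time scales (and hence the actual speed and cumulants), other initial conditions, and the genealogy. We settle these three questions.

One constant is needed. Let $\phi$ be the critical travelling wave, that is, the increasing solution of
\begin{equation}\label{eq:wave}
\tfrac12\phi''-\phi'=\beta\big(f(1-\phi)-(1-\phi)\big),\qquad\phi(-\infty)=0,\quad\phi(+\infty)=1,
\end{equation}
translated so that $\phi(x)\sim|x|e^x$ as $x\to-\infty$. Then $\phi(x)=(|x|+B+o(1))e^x$ for some $B\in\R$ (see Section~\ref{sec:wave}). With $\gamma_E$ denoting Euler's constant, put
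\[
\kappa_1=\pi^2\big(B+\gamma_E-\log(2\pi^2)\big),\qquad\kappa_n=\pi^2n!\,\zeta(n)\quad(n\ge2).
\]
{\em We prove the following for arbitrary initial configurations, with a universal constant $c>0$.
\begin{enumerate}
\item The speed $v_N=\lim_{t\to\infty}M_t/t$ and the cumulants of order $n\ge2$ satisfy
\begin{gather}
v_N=1-\frac{\pi^2}{2\log^2N}+\frac{3\pi^2\log\log N+\kappa_1}{\log^3N}+O\Big(\frac1{\log^{3+c}N}\Big),\label{eq:speed}\\
\lim_{t\to\infty}\frac{\Cum_n(M_t)}t=\frac{\pi^2n!\,\zeta(n)}{\log^3N}+O\Big(\frac1{\log^{3+c}N}\Big).\label{eq:cum}
\end{gather}
\item After a time $o(\log^3N)$, the recentred increments of $M$ converge on the time scale $\log^3N$ to the L\'evy process $\mathcal L$ with
\begin{equation}\label{eq:levy}
\log\E[e^{\theta\mathcal L_1}]=\Psi(\theta):=\kappa_1\theta+\pi^2\int_0^\infty(e^{\theta x}-1-\theta x)\,\Lambda(\dd x),\qquad\operatorname{Re}\theta<1,
\end{equation}
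where $\Lambda$ is the image of $x^{-2}\dd x$ under $x\mapsto\log(1+x)$.
\item In units of $\pi^{-2}\log^3N$, the genealogy converges to the Bolthausen--Sznitman coalescent.
\end{enumerate}}
The precise statements are Theorems~\ref{th:cum}, \ref{th:levy} and~\ref{th:gen}. Convergence of processes is always in the sense of finite-dimensional distributions.

\subsection{Related work}

The term of order $\log^{-2}N$ in \eqref{eq:speed} was predicted by Brunet and Derrida \cite{BD}. It was proved by B\'erard and Gou\'er\'e \cite{BG} for branching random walks; see the appendix of \cite{Mer} for the $N$-BBM. Mueller, Mytnik and Quastel \cite{MMQ} proved its analogue for the noisy FKPP equation, with an error $O(\log\log N/\log^3N)$. Berestycki and Tough \cite{BT} identified the limit of the stationary empirical measure of the binary $N$-BBM.

Berestycki, Berestycki and Schweinsberg \cite{BBS} obtained the Bolthausen--Sznitman coalescent for branching Brownian motion with absorption at a line. It also appears in exactly solvable models \cite{BDMM07,CM} and in a population model with beneficial mutations \cite{Sch}. The couplings of \cite{M16} do not preserve ancestry, and to our knowledge the genealogy of the $N$-BBM had not been determined.

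\subsection{Main ideas and overview of the proof}

The proofs in \cite{M11,M16} follow the rare particles which move far ahead and shift the front. We never isolate these events. We consider instead a product $\prod_i(1-u(x_i))$ over the particles, where $u$ is an approximate travelling wave of speed slightly below $1$. Without selection, this product is almost a martingale. Its drift therefore comes from the killed particles, and these lie near $M_t$ and are killed at the known rate $N/2$. A first moment computation then gives the Laplace transform of the exponential of an increment of $M$. With a different translate of $u$ for each of several inherited colours, the same computation gives the genealogy.

This requires that the system relax from any configuration in a time $o(\log^3N)$, which is proved in Section~\ref{sec:relax}. To control arbitrarily long times, we observe that under the monotone coupling, the derivative of a position with respect to an initial position is the indicator of ancestry. Fixation of colours thus implies mixing.

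Several tools are borrowed. The functionals $Y,Z$ and the moment estimates in an interval come from \cite{BBS,M11}, and the monotone coupling from \cite{BG,M16}. Product martingales go back to McKean \cite{McK} and Neveu \cite{Nev}. Short-time expansions of Laplace transforms are used for absorbed BBM in \cite{MS}. The Gamma integral which turns such an expansion into cumulants is used in \cite{BDMM07} for a solvable model. The link between the coalescent and stable subordinators is that of \cite{BLG,Pit}.

\section{Preliminaries on the $N$-BBM}

\subsection{Notation}

Throughout, $N$ is large and
\begin{gather*}
L=\log N,\qquad a=L+3\log L,\qquad\omega=\pi/a,\qquad\mu=\sqrt{1-\omega^2},\\
\ell=\log^2L,\qquad D=\ell^3,\qquad\tau=\ell^2L^2,\qquad t_*=2L^{5/2},\qquad h=L^{-1/200},\qquad T=hL^3.
\end{gather*}
Note that $e^a=NL^3$. No exponent has been optimised.

\emph{From now on all particles have drift $-\mu$.} For a configuration $x=(x_1,\dots,x_N)$ put
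\[
m(x)=\min_ix_i,\qquad\sigma(x)=\log\Big(\frac1N\sum_ie^{x_i}\Big),\qquad\osc(x)=\max_ix_i-\min_ix_i.
\]
Then $m\le\sigma$, and all particles lie in $[m,\sigma+L]$. Let $X_t$ be the ordered configuration at time $t$ and $(\F_t)$ the filtration of the system. We write $\sigma_t=\sigma(X_t)$ and $m_t=m(X_t)=M_t-\mu t$. The initial particles may carry one of $J$ colours, which children inherit. The proportion of colour $j$ is denoted by $p_j$.

Constants may depend on $q$, on $J$ and on the order of a moment. They never depend on $N$ or on the initial configuration. The symbol $\tO(\cdot)$ hides a power of $\log L$, and $\tO_1(\ep)$ is a random variable whose $L^1$ norm is $\tO(\ep)$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(L^{-K})$ for every $K$. This property is preserved under intersections of $L^{O(1)}$ events.

\subsection{Couplings}

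If the killed particles are allowed to go on moving and branching, we obtain the \emph{free} BBM. For an open interval $I$, the \emph{$I$-process} consists of the free particles whose paths have stayed in $I$ since a given starting time. A particle killed at time $s$ lies in $[m_{s-},m_s]$. This gives two inclusions, which we use repeatedly.
\begin{itemize}
\item As long as $m_s$ stays below the left end of $I$, the $N$-BBM contains the $I$-process.
\item Suppose that all particles start in $I$. As long as $m_s$ stays above the left end of $I$ and no particle of the $I$-process hits the right end, the $N$-BBM is contained in the $I$-process.
\end{itemize}
We say that a configuration \emph{dominates} another one if it has at least as many particles in every half-line $[y,\infty)$.

\begin{lemma}\label{lem:dom}
Consider a BBM from which particles are removed by a non-anticipating rule, started from a configuration dominated by $X_0$. It can be coupled with the $N$-BBM so that it is dominated by $X_t$ until it first has more than $N$ particles.
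\end{lemma}
\begin{proof}
Pair the particles of equal rank from the right, and give paired particles the same increments and branchings. Pair them anew after each branching or removal. Motion, branching and removal preserve domination. So does selection, as long as the smaller system has at most $N$ particles.
\end{proof}

Let $\chi(t)$ be the supremum, over all initial configurations with two colours, of the probability that both colours are present at time $t$.

\begin{lemma}\label{lem:contract}
The $N$-BBMs $X,X'$ started from ordered configurations $x,x'$ can be coupled so that, with $d=x'-x$, all coordinates of $X'_t-X_t$ lie in $[\min_id_i,\max_id_i]$, and
\[
\E[\osc(X'_t-X_t)]\le\chi(t)\osc(d).
\]
\end{lemma}
\begin{proof}
For all initial configurations, use the same branching times, the same ranks of the branching particles and the same numbers of children. At time $0$ and after each branching, attach fresh Brownian motions to the particles according to their ranks. The map $x\mapsto X_t$ is then a composition of additions of vectors, orderings, and copyings and deletions of coordinates. It is monotone and commutes with translations, which gives the first claim. It is also continuous and piecewise affine.

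Start the system from $x+sd$, where $s\in[0,1]$, and let $A_i(s)$ be the index of the initial ancestor of the $i$-th particle at time $t$. For fixed $s$, there are almost surely no ties just before the branchings or at time $t$. The orderings are then locally constant in $s$, and the derivative of the $i$-th position is $d_{A_i(s)}$. Hence
\[
\osc(X'_t-X_t)\le\int_0^1\osc\big((d_{A_i(s)})_i\big)\,\dd s.
\]
The integrand is the Lebesgue measure of the set of $r$ for which both $\{i:d_i\le r\}$ and $\{i:d_i>r\}$ have descendants at time $t$. Its expectation is at most $\chi(t)\osc(d)$.
\end{proof}

\subsection{The extreme particles}

\begin{lemma}\label{lem:left}
Let $\eta=L^{-1/2}$. If at most $\eta N$ initial particles are negative, then w.o.p.\ $m_s\ge-3L^{-1/6}$ for all $s\in[4\eta,5\eta]$.
\end{lemma}
\begin{proof}
Let $\delta=L^{-1/6}$. Call a free particle at time $5\eta$ \emph{fast} if its path has oscillation at least $\delta$. The following hold w.o.p.\ on $[0,5\eta]$, the first two by Gaussian tails and Markov's inequality, the last two by Chebyshev's inequality.
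\begin{enumerate}
\item There are at most $NL^{-3}$ fast particles.
\item No free path oscillates by $\delta$ within a time $L^{-2}$ (note that $\delta^2L^2\gg L$).
\item The negative initial particles have at most $1.1\eta N$ free descendants at time $5\eta$.
\item Every time interval of length $r\ge L^{-2}$ contains at least $0.4rN$ killings. (The killings form a compound Poisson process of mean rate $N/2$; use a grid of mesh $L^{-3}$.)
\end{enumerate}
Distinct killed particles have disjoint, non-empty sets of free descendants. By 1 and 3, fewer than $1.2\eta N$ particles are killed in $(-\infty,-\delta]$. By 4, no lineage can then stay alive in this half-line throughout $[0,3\eta]$. Consequently, a particle killed in $(-\infty,-2\delta]$ after time $3\eta$ has only fast descendants, and there are at most $NL^{-3}$ such killings.

If $m_s<-3\delta$ for some $s\in[4\eta,5\eta]$, then by 2 a living lineage stayed below $-2\delta$ during $[s-L^{-2},s]$. By 4 this forces $0.4NL^{-2}$ killings below $-2\delta$, a contradiction.
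\end{proof}

\begin{lemma}\label{lem:diam}
There is $c'>0$ such that for all $n\ge1$ and $t,r\ge0$,
\[
\E[\osc(X_t)^n]+\E\Big[\sup_{s\le r}|m_{t+s}-m_t|^n\Big]\le C\big((L+r)^n+Ne^{-c't}\osc(X_0)^n\big).
\]
\end{lemma}
\begin{proof}
Let $O_r$ be the largest oscillation of a path in a free BBM started from $N$ particles and run for a time $r$. A first moment bound gives $\P(O_r>Cr)\le CNe^{-r}$, hence $\E[O_r^n]\le C(L+r)^n$.

Let $r\le t$. By comparison with a Yule process, the right-most particle at time $t-r$ has more than $N$ free descendants at time $t$, except with probability $Ne^{-\beta r}$. One of its descendants has then been killed, at a moment when all survivors were to its right. It follows that $\osc(X_t)\le3O_r$, where $O_r$ refers to $[t-r,t]$. Thus $\P(\osc(X_t)>Cr)\le CNe^{-c'r}$ for $r\le t$. On $\{\osc(X_t)>Ct\}$ we use $\osc(X_t)\le\osc(X_0)+2O_t$. This bounds the first term. For the second, $|m_{t+s}-m_t|\le\osc(X_t)+O_r$, where $O_r$ now refers to $[t,t+r]$.
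\end{proof}

\section{Branching Brownian motion in an interval}

For $I=(z,z+b)$, put $w_I(x)=\sin(\pi(x-z)/b)\Ind_I(x)$. In this section $I=(0,b)$ and $L/2\le b\le2L$; other intervals are obtained by translation. We consider the $I$-process with a drift $-\nu$, where $|\nu-1|\le20L^{-2}$, started from finitely many points $x_i\in I$. Write $\langle g\rangle_t$ for the sum of a function $g$ over its particles at time $t$, and set
\[
\gamma=\tfrac12\big(1-\nu^2-\pi^2/b^2\big),\qquad\gamma_+=\gamma\vee0,\qquad V_t=\sum_ie^{x_i-b}\big(1+tL^{-2}w_I(x_i)\big).
\]
By the many-to-one formula, the mean density of the descendants of a particle at $x$ is $e^{\gamma t+\nu(x-y)}k_t(x,y)$, where
\[
k_t(x,y)=\frac2b\sum_{n\ge1}e^{-(n^2-1)\pi^2t/(2b^2)}\sin\frac{n\pi x}b\sin\frac{n\pi y}b.
\]
In particular, $e^{-\gamma t}\langle e^{\nu x}w_I\rangle_t$ is a martingale. For $t\le L^2$, the kernel $k_t$ is at most a constant times the density of Brownian motion killed outside $I$. Moreover,
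\begin{equation}\label{eq:kernel}
k_t(x,y)=\frac2bw_I(x)w_I(y)\big(1+O(e^{-t/L^2})\big),\qquad t\ge L^2.
\end{equation}
Since $e^{\nu x}=e^x(1+O(1/L))$ on $I$, we get
\begin{equation}\label{eq:first}
\E\langle e^x\rangle_t\le Ce^{\gamma t}\langle e^x\rangle_0\quad(t\ge0),\qquad
\E\langle e^x\rangle_t\le Ce^{\gamma t}\langle e^xw_I\rangle_0\quad(t\ge L^2).
\end{equation}

\begin{lemma}\label{lem:strip}
\textup{(i)} The expected number of particles hitting $b$ before time $t$, and the integral $\int_0^t\E\langle e^{-3(b-x)/2}\rangle_r\,\dd r$, are both at most $Ce^{\gamma_+t}V_t$.

\textup{(ii)} If $0\le g\le1$, or if $g(x)=b^{-2}e^{\nu x}w_I(x)$, then $\Var\langle g\rangle_t\le Ce^{2\gamma_+t}(e^b/b^3)^2V_t$.
\end{lemma}
\begin{proof}
By independence, we may start from a single particle at $x$. The Green function of killed Brownian motion is at most $2(b-y)$. Together with \eqref{eq:kernel}, this gives
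\[
\int_0^tk_r(x,y)\,\dd r\le C(b-y)\big(1+tL^{-2}w_I(x)\big).
\]
Integration against $e^{x-y-3(b-y)/2}$ gives the second bound in (i). The derivative at $y=b$, which is the flux through $b$, gives the first.

For (ii), let $g_r(x)=\E^x\langle g\rangle_r$. We claim that
\begin{equation}\label{eq:gr}
g_r(x)\le Ce^{\gamma r}(e^b/b^3)e^{-3(b-x)/4},\qquad r\ge0.
\end{equation}
For the second choice of $g$ this is clear, since $g_r=e^{\gamma r}g$. For the first choice and $x\le b/2$, it follows from $g_r(x)\le Ce^{\gamma r+x}$. For $x\ge b/2$ and $y\le b/4$ we have $k_r(x,y)\le Cy(b-x)/b^3$. Indeed, this follows from \eqref{eq:kernel} if $r\ge L^2$. For smaller $r$ it follows by scaling, because the Dirichlet heat kernel of $(0,1)$ is smooth away from the diagonal, up to time $0$, and vanishes on the boundary. Thus $g_r(x)\le Ce^{\gamma r+x}((b-x)/b^3+e^{-b/4})$, which proves \eqref{eq:gr}.

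The many-to-two formula (see \cite[Section 3]{M11}) reads
\[
\E[\langle g\rangle_t^2]=\E\langle g^2\rangle_t+\beta f''(1)\int_0^t\E\langle g_{t-r}^2\rangle_r\,\dd r.
\]
Insert \eqref{eq:gr}. Bound the first term by \eqref{eq:first}, and the second as in (i), using $e^{\gamma r}e^{2\gamma(t-r)}\le e^{2\gamma_+t}$.
\end{proof}

\section{An approximate travelling wave}\label{sec:wave}

We use the following classical fact (see \cite{YR} and \cite[Section 4]{M11}): equation \eqref{eq:wave} has an increasing solution, unique up to translation, and it is equivalent to a positive multiple of $|x|e^x$ at $-\infty$. We have normalised this multiple to be $1$.

Let $R(v)=v+2\beta(f(1-v)-(1-v))$. Then $R(0)=R'(0)=0$, $R(1)=1$ and $0\le R''\le C$ on $[0,1]$. Equation \eqref{eq:wave} says that $(e^{-x}\phi)''=e^{-x}R(\phi)$. As $e^{-x}\phi(x)\to0$ at $+\infty$, we get
\[
e^{-x}\phi(x)=\int_x^\infty(z-x)e^{-z}R(\phi(z))\,\dd z.
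\]
Let $x\to-\infty$ and use $R(\phi(z))\le C(1\wedge e^{1.8z})$. This gives the expansion of $\phi$ stated in the introduction, with
\begin{equation}\label{eq:B}
\int_\R e^{-z}R(\phi(z))\,\dd z=1,\qquad\int_\R ze^{-z}R(\phi(z))\,\dd z=B.
\end{equation}
Now define
\[
u(x)=\int_0^\infty e^{-\mu z}\,\frac{\sin\omega z}\omega\,R(\phi(x+z))\,\dd z,\qquad\text{so that}\qquad u''-2\mu u'+u=R(\phi).
\]
Let $f_N(s)=\sum_kq(k)s^{k\wedge N}$.

\begin{lemma}\label{lem:u}
We have $-Ce^{-a}\le u\le1$ and $|u(x)|\le Ce^{0.9x}$. Furthermore,
\begin{gather}
u(x)=e^{\mu x}\big(\omega^{-1}\sin(\omega(B-x))+O(\omega+e^{x/2})\big),\qquad x\le0,\label{eq:uas}\\
\big|-\tfrac12u''+\mu u'+\beta\big(f_N(1-u)-(1-u)\big)\big|(x)\le C\omega^2e^{3x/2}+CL^2N^{-2},\qquad x\in\R.\label{eq:res}
\end{gather}
\end{lemma}
\begin{proof}
Since $|e^{-\mu z}\omega^{-1}\sin\omega z-ze^{-z}|\le C\omega^2(1+z)^3e^{-\mu z}$, we have
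\begin{equation}\label{eq:uphi}
|u-\phi|(x)\le C\omega^2(1\wedge e^{0.9x}),\qquad(|u|+\phi)(x)\le C(1\wedge e^{0.9x}).
\end{equation}
Next, $1-u(x)$ is the integral of $\omega^{-1}\sin\omega z$ against $e^{-\mu z}(1-R(\phi(x+z)))$. The latter is non-negative and decreasing in $z$, so $u\le1$. For \eqref{eq:uas}, write
\[
e^{-\mu x}u(x)=\omega^{-1}\operatorname{Im}\Big(e^{-i\omega x}\int_x^\infty e^{(i\omega-\mu)z}R(\phi(z))\,\dd z\Big).
\]
Extending the integral to $\R$ changes the right side by $O(e^{x/2})$, because $|\sin y|\le|y|$. By \eqref{eq:B}, the integral over $\R$ is $e^{i\omega B}+O(\omega^2)$.

For a large constant $C'$, the function $u$ is positive on $[-a+C',-C']$ by \eqref{eq:uas}, and on $[-C',\infty)$ by \eqref{eq:uphi}. For $x\le-a+C'$, \eqref{eq:uas} gives $|u(x)|\le Ce^{\mu x}(1+|x+a|)\le Ce^{-a}$.

Finally, the left side of \eqref{eq:res} equals $\frac12|R_N(u)-R(\phi)|$, where $R_N$ is defined like $R$ with $f_N$ in place of $f$. If $u\ge0$, then $|R_N(u)-R(u)|\le Cu/N$. If $-1/N\le u<0$, then $|R_N(u)|\le C|u|/N$. In both cases,
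\[
|R_N(u)-R(\phi)|\le C(|u|+\phi)|u-\phi|+C|u|/N.
\]
We conclude by \eqref{eq:uphi} and $|u|/N\le\omega^2u^2+\omega^{-2}N^{-2}$.
\end{proof}

\section{Relaxation from an arbitrary configuration}\label{sec:relax}

We first locate the system up to an error $D$. We then introduce a weight $Z$, and show that after the time $t_*$, the left-most particle is close to $\log Z$ with high probability.

\subsection{A priori bounds}

\begin{lemma}\label{lem:lower}
Let $b=L-2\ell$. Suppose that $X_0$ dominates a family of points $x_i\in[1,b-1]$ with $Ne^{-\ell}\le\sum_ie^{x_i}\le L^3Ne^{-\ell}$, and put
\[
y=\log\Big(\frac{2\pi}{Nb^2}\sum_ie^{x_i}\sin\frac{\pi x_i}b\Big)=-\ell+O(\log L).
\]
Then w.o.p., $m_t\ge y-CL^{-1/6}-C\ell t/L^3$ for all $t\in[\tau,L^3]$.
\end{lemma}
\begin{proof}
Let $\eta=L^{-1/2}$ and fix $t\in[\tau-1,L^3]$. Choose $\nu$ such that $\gamma t=-y+\log(1-\eta/2)$. Then $0<\gamma\le3/(\ell L^2)$ and $|\nu-1|\le20L^{-2}$. Since $2\gamma=\mu^2-\nu^2+\pi^2(a^{-2}-b^{-2})$, we have
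\begin{equation}\label{eq:shift}
(\nu-\mu)t=y+O(\eta+\ell t/L^3).
\end{equation}
Start a BBM from the $x_i$ and kill particles outside the moving interval $(\nu-\mu)r+(0,b)$, where $r$ is time. Seen from the interval, this is the $(0,b)$-process with drift $-\nu$. Let $n_r$ be its size.

For $r\le\ell L^2$, \eqref{eq:first} gives $\E[n_r]\le CL^3Ne^{-\ell}$. For $\ell L^2\le r\le t$, \eqref{eq:kernel} gives
\[
\E[n_r]=Ne^{y+\gamma r}(1+O(1/L)),
\]
and $e^{y+\gamma r}$ increases to $1-\eta/2$ at $r=t$. By Lemma~\ref{lem:strip}, for all $r\le t$,
\[
\Var(n_r)\le L^Ce^{2\gamma t}e^b\sum_ie^{x_i}\le L^CN^2e^{-\ell}.
\]
So w.o.p., $n_t\ge(1-\eta)N$, and $n_r\le(1-\eta/4)N$ for all multiples $r\le t$ of $1/L$. By Chebyshev's inequality, the free descendants of $(1-\eta/4)N$ particles number at most $N$ after a time $1/L$, w.o.p. Hence $\sup_{r\le t}n_r\le N$ w.o.p.

By Lemma~\ref{lem:dom}, w.o.p.\ at most $\eta N$ particles of $X_t$ lie to the left of the point \eqref{eq:shift}. Apply this to all multiples $t$ of $\eta$ and use Lemma~\ref{lem:left}.
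\end{proof}

\begin{proposition}\label{prop:crude}
W.o.p., $\sigma_0-D\le m_t\le\sigma_t\le\sigma_0+D$ for all $t\in[2\tau,L^3/D]$. Consequently, for each $t\ge2\tau$, w.o.p.
\begin{equation}\label{eq:conf}
\text{all $m_s$ and $\sigma_s$ with $t\le s\le t+L^3/(2D)$ lie in one interval of length $2D$.}
\end{equation}
\end{proposition}
\begin{proof}
Assume that $\sigma_0=0$. All particles are then at most at $L$, and those below $-1$ contribute at most $N/e$ to $\sum_ie^{x_i}=N$. So for some integer $j\in[-1,L]$, there are $k\ge Ne^{-j}/(10L)$ particles in $[j,j+1)$. Let $z$ be the point of $[1,L-2\ell-1]$ closest to $j$, and $k'=\lceil Ne^{-\ell-z}\rceil$. Then $2k'\le N\wedge e^{2\ell}k$.

Run a BBM from these $k$ particles for the time $r=3\ell/\beta$. Remove any particles in excess of $2k'$, without regard to positions. By comparison with a Yule process, each initial particle has at least $2e^{2\ell}$ free descendants w.o.p., so by Markov's inequality the population reaches $2k'$ w.o.p. Given the tree, each particle is below $j-2r$ with probability at most $e^{-r/2}$. By Markov's inequality and Lemma~\ref{lem:dom}, $X_r$ has w.o.p.\ $k'$ particles above $j-2r\ge z-2r-2$. Lemma~\ref{lem:lower}, translated and applied to $k'$ particles at $z$, gives $m_t\ge-C\ell$ on $[2\tau,L^3]$ w.o.p.

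For the upper bound, note that $e^{\sigma_t-(1-\mu)t}$ is a supermartingale. Hence $\sigma_{2\tau}\le C\ell^2$ w.o.p. Start the $(-D,a+D)$-process at time $2\tau$; it has $\gamma=O(D/L^3)$. By Lemma~\ref{lem:strip}(i), w.o.p.\ it does not hit $a+D$ before time $L^3/D$, and so it contains the $N$-BBM. By \eqref{eq:first} and Markov's inequality, w.o.p.\ $\sigma_t\le D/2$ at the times $t=2\tau,2\tau+1,\dots$ up to $L^3/D$. The maximal inequality for the supermartingale covers the times in between.

The last statement follows from the Markov property at time $t-2\tau$.
\end{proof}

\subsection{The processes $Z$ and $Y$}

Put $w=w_{(0,a)}$. For a configuration $x$, define
\[
Y=\frac{2\pi}{Na^2}\sum_ie^{x_i},\qquad Z=\frac{2\pi}{Na^2}\sum_ie^{x_i}w(x_i-m),
\]
and let $Z_j$ be the contribution of colour $j$ to $Z$. We write $Y(t),Z(t),Z_j(t)$ for their values at $X_t$. If $m=O(D)$ and the ends of $I$ are within $O(D)$ of $0$ and $a$, then
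\begin{equation}\label{eq:change}
\text{$e^xw_I(x)$ and $e^{\mu x}w_I(x)$ both equal }e^x\big(w(x-m)+O(D/L)\big),\qquad x\in\R.
\end{equation}
Call a configuration \emph{spread} if $Y\le L^{1/2}Z$ and $\sigma-m\le2D$. This notion is invariant under translations. If a spread configuration has $1/2\le Z\le2$, then
\begin{equation}\label{eq:spread}
\sigma=O(\log L),\qquad|m|<3D,\qquad\sum_ie^{x_i-a}\le CL^{-1/2}.
\end{equation}
In particular all its particles lie below $a$. For the $I$-process started from it, with $I$ as in \eqref{eq:change} and with right end $a'$, we have
\begin{equation}\label{eq:V}
\gamma=O(D/L^3),\qquad V_r\le Ce^{a-a'}\big(L^{-1/2}+r/L^3\big).
\end{equation}

\begin{lemma}\label{lem:find}
Let $t\ge2\tau$ and $t_k=t+kL^2$. W.o.p., $X_{t_k}$ is spread for some $0\le k<D$.
\end{lemma}
\begin{proof}
Translate so that $\sigma_t=0$, and let $I=(-3D,a+3D)$. Let $A_k$ be the event that all particles stay in $I$ during $[t,t_k]$, and that $|m_{t_i}|\le2D$ and $Z(t_i)<L^{-1/2}Y(t_i)$ for all $i<k$. By \eqref{eq:first} and \eqref{eq:change},
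\[
\E[Y(t_{k+1})\Ind_{A_{k+1}}\mid\F_{t_k}]\le CL^{-1/2}Y(t_k)\Ind_{A_k}.
\]
Let $n=\lceil D\rceil$. If \eqref{eq:conf} holds and none of the configurations is spread, then $A_n$ occurs and $Y(t_n)\ge e^{-2D}Y(t_0)$. This has probability at most $e^{2D}(CL^{-1/2})^n$.
\end{proof}

\begin{lemma}\label{lem:sharp}
If $X_0$ is spread, then w.o.p.\ $m_t\ge\log Z(0)-CL^{-1/6}-C\ell t/L^3$ for all $t\in[\tau,L^3]$.
\end{lemma}
\begin{proof}
Translate so that $Z(0)=1$. Apply Lemma~\ref{lem:lower}, with the origin moved to $\ell$, to the particles in $[\ell+1,L-\ell-1]$. By \eqref{eq:change} and \eqref{eq:spread}, its hypothesis holds and $y=-\ell+O(DL^{-1/2})$.
\end{proof}

\begin{lemma}\label{lem:stable}
Let $t\ge2\tau$, $L^2\le r\le2T$ and $\ep=L^{-1/2}+r/L^3$. The colours may be assigned at any time up to $t$. Outside an event of probability $\tO(\ep^{1/4})$, if $X_t$ is spread, then
\[
|Z_j(t+r)-Z_j(t)|\le\ep^{1/4}Z(t)\ \text{ for all $j$},\qquad Y(t+r)\le L^{1/4}Z(t).
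\]
\end{lemma}
\begin{proof}
Work on the event that $X_t$ is spread, and translate so that $Z(t)=1$. At time $t$, start the $I_\pm$-processes, where $I_\pm=(\pm3D,a)$. By \eqref{eq:conf}, \eqref{eq:V} and Lemma~\ref{lem:strip}(i), outside an event of probability $C\ep$, the $N$-BBM contains the $I_+$-process and is contained in the $I_-$-process up to time $t+r$.

Let $Z_j^\pm$ be the sum of $\frac{2\pi}{Na^2}e^{\mu x}w_{I_\pm}(x)$ over the particles of colour $j$ of the $I_\pm$-process at time $t+r$. Let $Y^-$ be the sum of $\frac{2\pi}{Na^2}e^x$ over the whole $I_-$-process. When the inclusions hold, $Y(t+r)\le Y^-$, and by \eqref{eq:change},
\[
Z_j^+-CDY^-/L\le Z_j(t+r)\le Z_j^-+CDY^-/L.
\]
Given $\F_t$, the mean of $Y^-$ is at most $C$, by \eqref{eq:first}. The mean of $Z_j^\pm$ is $Z_j(t)+O(D\ep)$, by the martingale property and \eqref{eq:change}. Its variance is at most $C\ep$, by Lemma~\ref{lem:strip}(ii). Markov's inequality finishes the proof.
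\end{proof}

\subsection{Equilibrium}

We say that a coloured configuration is \emph{in equilibrium} if
\begin{itemize}
\item it is spread,
\item $|e^{-m}Z_j-p_j|\le h^{10}$ for every colour $j$, and
\item at least $L$ particles lie in $[m,m+h^{10}]$.
\end{itemize}

\begin{proposition}\label{prop:eq}
For each $t\ge t_*$, $X_t$ is in equilibrium with probability at least $1-h^{10}$.
\end{proposition}
\begin{proof}
Let $\delta=L^{-1/8}$ and recall that $h^{10}=L^{-1/20}$. We apply Lemma~\ref{lem:find} at time $t-L^{5/2}$ and take a union bound over $k$. It is then enough to fix $k$, to work on the event that $X_{t_k}$ is spread, and to discard events of probability $\tO(\delta)$. Translate so that $Z(t_k)=1$, and let $t'=t-\tau$.

By Lemma~\ref{lem:sharp}, $m_s>-\delta$ on $[t',t]$. By Lemma~\ref{lem:stable} and \eqref{eq:conf}, $X_{t'}$ and $X_t$ are spread, and both $Z_j(t')$ and $Z_j(t)$ equal $Z_j(t_k)+O(\delta)$. By \eqref{eq:V} and Lemma~\ref{lem:strip}(i), $X_t$ is contained in the $(-\delta,a)$-process started at time $t'$.

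For $y\ge0$, let $n_j(y)$ be the number of particles of colour $j$ above $y-\delta$ in this process at time $t$. Given $\F_{t'}$, its mean is computed from \eqref{eq:kernel}, and its variance is at most $CN^2L^{-1/2}$ by Lemma~\ref{lem:strip}(ii). For $y=0$ and $y=L^{-1/17}$, we may therefore assume that
\begin{equation}\label{eq:profile}
n_j(y)/N=Z_j(t)(1+y)e^{-y}+O(\delta).
\end{equation}
The choice $y=0$ gives $p_j(t)\le Z_j(t)+O(\delta)$. Since $\sum_jp_j(t)=1$ and $\sum_jZ_j(t)=1+O(\delta)$, we obtain $p_j(t)=Z_j(t)+O(\delta)$. For $y=L^{-1/17}$ we have $y^2\gg\delta$, so at least $Ny^2/3$ particles of $X_t$ lie in $[-\delta,y]$. In particular $|m_t|\le L^{-1/17}$, and the three conditions follow.
\end{proof}

Taking a fixed $y$ in \eqref{eq:profile} shows in addition that the empirical measure seen from $m_t$ converges to $ye^{-y}\dd y$, in agreement with \cite{M16,BT}. Combining Proposition~\ref{prop:eq} with Lemma~\ref{lem:stable} gives:

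\begin{corollary}\label{cor:slow}
Let $t\ge t_*$ and $L^2\le r\le2T$. With probability $1-O(h^{1/5})$, $X_{t+r}$ is in equilibrium, $|m_{t+r}-m_t|\le h^{1/5}$, and $|p_j(t+r)-p_j(t)|\le h^{1/5}$ for all $j$.
\end{corollary}

\section{The system on the time scale $\log^3N$ and beyond}

We can now state the main results.

\begin{theorem}\label{th:cum}
Let $N$ be large enough. For every initial configuration, $M_t/t$ converges almost surely to a constant $v_N$, and $\Cum_n(M_t)/t$ converges for every $n\ge1$. The limits do not depend on the initial configuration. They satisfy \eqref{eq:speed} and \eqref{eq:cum} with $c=1/2000$.
\end{theorem}

\begin{theorem}\label{th:levy}
For arbitrary initial configurations and arbitrary times $t_N\ge2L^{5/2}$, the finite-dimensional distributions of $(M_{t_N+sL^3}-M_{t_N}-\mu sL^3)_{s\ge0}$ converge to those of $\mathcal L$ as $N\to\infty$.
\end{theorem}

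Recall that in the Bolthausen--Sznitman coalescent $\Pi$, each set of $k\ge2$ blocks among $b$ merges at rate $\int_0^1x^{k-2}(1-x)^{b-k}\dd x$. Sample $n$ particles uniformly at time $t_N$. Let $\Pi^N(s)$ be the partition of $\{1,\dots,n\}$ according to their ancestors at time $t_N-sL^3/\pi^2$.

\begin{theorem}\label{th:gen}
Let $\pi^2t_N/L^3\to s_\infty\in(0,\infty]$. For arbitrary initial configurations, the finite-dimensional distributions of $(\Pi^N(s))_{0\le s<s_\infty}$ converge to those of $\Pi$ restricted to $\{1,\dots,n\}$.

In the stationary system, let $\mathcal T_n$ be the time back to the most recent common ancestor of the sample. Then $\pi^2\mathcal T_n/L^3$ converges, in law and with all moments, to the corresponding time for $\Pi$.
\end{theorem}

In particular, $\E[\mathcal T_2]\sim\pi^{-2}\log^3N$, $\E[\mathcal T_3]/\E[\mathcal T_2]\to5/4$ and $\E[\mathcal T_4]/\E[\mathcal T_2]\to25/18$, as predicted in \cite{BDMM07}.

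All three theorems rest on one estimate for a step of length $T$. For $t\ge t_*$, write
\[
\Delta=m_{t+T}-m_t,\qquad p=(p_j(t))_j,\qquad p'=(p_j(t+T))_j,\qquad c_*=\log(2\pi^2)-B.
\]

\begin{proposition}\label{prop:step}
Uniformly in $t\ge t_*$, $\lambda\in[1,2]^J$ and $s>0$,
\[
\E\big[e^{-se^\Delta\lambda\cdot p'}\,\big|\,\F_t\big]
=e^{-s\lambda\cdot p}\Big(1+\pi^2h\sum_jp_j\,s\lambda_j\big(\log(s\lambda_j)+c_*\big)\Big)+\tO_1(h^{6/5}).
\]
\end{proposition}

\subsection{Proof of Proposition \ref{prop:step}}

The left side lies in $[0,1]$ and decreases in $s$. The main term on the right is $1+O(h^2)$ for $s\le h^2$, and $O(h^2)$ for $s\ge\ell$. It is therefore enough to treat $h^2\le s\le\ell$. We write $\lambda_j$ for $s\lambda_j$, so that $h^2\le\lambda_j\le2\ell$, and we put $\delta=h^{1/5}$.

Move the origin of time to $t$ and the origin of space to $m_t$. By Proposition~\ref{prop:eq}, we may restrict all expectations to the event that $X_0$ is in equilibrium. Then $Z(0)=1+O(h^{10})$. We also replace each number of children $k$ by $k\wedge N$, which does not change the coloured $N$-BBM.

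Let $a'=a+\log(1/h)$ and $I=(-3D,a')$. Let $H$ be the first time at which $|m|\ge3D$ or a particle reaches $a'$. Before $H$, the $N$-BBM is contained in the $I$-process, and all killings take place in $(-3D,3D)$. By \eqref{eq:V}, Lemma~\ref{lem:strip}(i) and \eqref{eq:conf},
\begin{equation}\label{eq:H}
V_T\le Ch^2,\qquad\P(H\le T)\le Ch^2.
\end{equation}

\paragraph{The product.}
Set $u_j(x)=u(x-a+\log(2\pi^2\lambda_j))$. Since $\omega a=\pi$ and $e^a=NL^3$, Lemma~\ref{lem:u} gives
\begin{align}
u_j(x)&=\frac{2\pi\lambda_j}{Na^2}\,e^x\big(w(x)+O(D/L)\big),&&x\in I,\label{eq:bulk}\\
u_j(x)&=\frac{2\pi^2\lambda_j}{NL^3}\,e^x\big(x+\log\lambda_j+c_*+O(D/L)\big),&&|x|\le3D.\label{eq:edge}
\end{align}
(Where the argument of $u$ is positive, \eqref{eq:bulk} follows from $|u|\le1$.) Let
\[
\Phi=\prod_i\big(1-u_{j(i)}(x_i)\big),
\]
where $j(i)$ is the colour of particle $i$. By Lemma~\ref{lem:u}, $0\le\Phi\le2$ for every configuration of at most $2N$ particles.

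Consider a configuration in $I$ which is in equilibrium, with $|m|<3D$ and $Z\le h^{-2}$. It satisfies $Y\le L^{0.51}$ and $e^m\le2h^{-2}$. By \eqref{eq:bulk},
\[
\sum_iu_{j(i)}(x_i)=\sum_j\lambda_jZ_j+\tO(L^{-0.49})=e^m\sum_j\lambda_jp_j+\tO(h^8),
\]
and the sum of the absolute values is $\tO(h^{-2})$. Also $e^{x_i-a}\le CL^{-0.49}$ for every $i$. Using $|u(x)|\le Ce^{0.9x}$, we conclude that
\begin{equation}\label{eq:Phi}
\max_i|u_{j(i)}(x_i)|\le L^{-1/4},\qquad\Phi=\exp\Big(-e^m\sum_j\lambda_jp_j\Big)+O(h^2).
\end{equation}
This applies to $X_0$. By \eqref{eq:H}, \eqref{eq:first} and Proposition~\ref{prop:eq}, it applies to $X_T$, and $H>T$, outside an event of probability $Ch^2$.

\paragraph{The drift of the product.}
Apply Dynkin's formula to $\Phi$ up to time $T\wedge H$. Motion and branching, before selection, contribute for each particle at most twice the left side of \eqref{eq:res}, suitably translated. By Lemma~\ref{lem:strip}(i), their total expected contribution is
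\[
\tO(\omega^2h^{-3/2}V_T)+O(TL^2/N)=O(h^2).
\]
At a selection, remove the particles one by one. The removal of a particle of colour $j$ at $x$ changes $\Phi$ by $\Phi^+u_j(x)$, where $\Phi^+$ is the value just after this removal. The selection at time $H$, if there is one, contributes $O(h^2)$ by \eqref{eq:H}. Thus
\begin{equation}\label{eq:dynkin}
\E\big[e^{-e^\Delta\lambda\cdot p'}\,\big|\,\F_0\big]=e^{-\lambda\cdot p}+\E\Big[\sum_{\text{killings before }T\wedge H}\Phi^+u_j(x)\,\Big|\,\F_0\Big]+\tO_1(h^2).
\end{equation}

\paragraph{The typical killings.}
Call a killing at time $r$ \emph{typical} if
\begin{itemize}
\item $L^2\le r<T\wedge H$,
\item the branching which causes it produces at most $L^{1/8}$ children, and
\item $X_{r-}$ is in equilibrium, $|m_{r-}|\le\delta$, and $|p_j(r-)-p_j|\le\delta$ for all $j$.
\end{itemize}
Branchings occur at the constant rate $\beta N$, with independent numbers of children. By Corollary~\ref{cor:slow}, \eqref{eq:H} and the second moment of $q$, the expected number of atypical killings in $[0,T]$ is at most
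\[
CN\big(L^2+h^2T+L^{-1/8}T+\delta T\big)\le C\delta NT.
\]
The numbers of killings and of net births of colour $j$ in $[0,T]$ differ by at most $N$. The latter has compensator $(N/2+O(1))\int_0^Tp_j(r)\,\dd r$. By Corollary~\ref{cor:slow} again,
\begin{equation}\label{eq:count}
\E[\#\{\text{typical killings of colour }j\}\mid\F_0]=\frac{NT}2\big(p_j+\tO_1(\delta)\big).
\end{equation}
A typical killing takes place at a point $|x|\le2\delta$, by the third condition of equilibrium. By \eqref{eq:Phi}, it has $\Phi^+=e^{-\lambda\cdot p}+\tO(\delta)$. By \eqref{eq:edge}, the typical killings thus contribute to \eqref{eq:dynkin} the amount
\[
\pi^2h\,e^{-\lambda\cdot p}\sum_jp_j\lambda_j(\log\lambda_j+c_*)+\tO_1(h\delta).
\]

\paragraph{The atypical killings.}
By \eqref{eq:edge}, every killing before $H$ has $|\Phi^+u_j(x)|=\tO(e^x/(NL^3))$. It remains to show that the sum of $e^x$ over the atypical killings before $T\wedge H$ has mean $\tO(\delta NT)$. By \eqref{eq:count}, the same sum over the typical killings has mean $\frac{NT}2(1+\tO(\delta))$. So it is enough to prove that
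\begin{equation}\label{eq:flux}
\E\Big[\sum_{\text{killings before }T\wedge H}e^x\,\Big|\,\F_0\Big]\le\frac{NT}2\big(1+O(\delta)\big).
\end{equation}
Let $g(x)=e^{\mu x}(a'-x)/a'$. This function is non-negative on $I$, equals $e^x(1+O(D/L))$ for $|x|\le3D$, and satisfies $\frac12g''-\mu g'+\frac12g=\frac12\omega^2g$. Let $\langle\cdot\rangle_r$ refer to the $I$-process. Dynkin's formula for $\sum_ig(x_i)$ gives
\[
\E\Big[\sum_{\text{killings before }T\wedge H}g(x)\,\Big|\,\F_0\Big]\le\langle g\rangle_0+\frac{\omega^2}2\int_0^T\E[\langle g\rangle_r\mid\F_0]\,\dd r.
\]
By \eqref{eq:first} and \eqref{eq:spread}, the term $\langle g\rangle_0$ and the times $r\le\ell L^2$ contribute $\tO(NL^{5/2})=O(\delta NT)$. For $r\ge\ell L^2$, use \eqref{eq:kernel}, \eqref{eq:change} and $\int_0^1(1-y)\sin(\pi y)\,\dd y=1/\pi$ to get
\[
\E[\langle g\rangle_r\mid\F_0]=\frac{Na^2}{2\pi}\cdot\frac2\pi\,\big(1+O(Dh)\big)=\frac N{\omega^2}\big(1+O(Dh)\big).
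\]
This proves \eqref{eq:flux} and the proposition.\qed

\subsection{Proof of Theorem \ref{th:levy}}

Let $\bar\Delta=\Delta\Ind_{(|\Delta|\le2D)}$. By \eqref{eq:conf}, $\bar\Delta=\Delta$ w.o.p., so Proposition~\ref{prop:step} holds for $\bar\Delta$ as well. For $\operatorname{Re}\theta<1$ and $\theta\neq0$,
\[
\Gamma(-\theta)\big(e^{\theta\bar\Delta}-1\big)=\int_0^\infty s^{-\theta-1}\big(e^{-se^{\bar\Delta}}-e^{-s}\big)\,\dd s.
\]
Let $\theta$ stay in a bounded set, with $|\operatorname{Re}\theta|\le1/D$. The range $s\notin[e^{-3D},e^{3D}]$ contributes $O(e^{-D})$. On the remaining range, $\int|s^{-\theta-1}|\,\dd s\le CD$. We may therefore integrate Proposition~\ref{prop:step} with one colour, which yields the term $\pi^2h(\Gamma'(1-\theta)+c_*\Gamma(1-\theta))$. Now, for $|\theta|<1$,
\[
\pi^2\,\frac{\Gamma'(1-\theta)+c_*\Gamma(1-\theta)}{\Gamma(-\theta)}=\pi^2(\gamma_E-c_*)\theta+\pi^2\sum_{n\ge2}\zeta(n)\theta^n=\Psi(\theta),
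\]
because $\int x^n\Lambda(\dd x)=n!\zeta(n)$. By analyticity, the outer terms agree for $\operatorname{Re}\theta<1$. Hence
\begin{equation}\label{eq:fourier}
\E[e^{\theta\bar\Delta}\mid\F_t]=1+h\Psi(\theta)+\tO_1(h^{6/5}).
\end{equation}
Take $\theta$ imaginary and condition successively over $O(1/h)$ steps, allowing $\theta$ to depend on the step. The total error is $\tO(h^{1/5})$. This gives the convergence of the joint characteristic functions of increments between times in $t_N+T\mathbf N$. Corollary~\ref{cor:slow} extends it to all times.\qed

\medskip
For later use, Cauchy's formula on the circle $|\theta|=1/D$ turns \eqref{eq:fourier} into
\begin{equation}\label{eq:moments}
\E[\bar\Delta^n\mid\F_t]=h\kappa_n+\tO_1(h^{6/5}),\qquad n\ge1.
\end{equation}

\subsection{The colour frequencies and fixation}

For $\lambda\in[1,2]^J$, put $F_\lambda(p)=\log(\lambda\cdot p)$ and $\lambda^\alpha=(\lambda_j^\alpha)_j$. By Frullani's formula,
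\[
F_\lambda(p')=\int_0^\infty\big(e^{-se^{\bar\Delta}}-e^{-se^{\bar\Delta}\lambda\cdot p'}\big)\frac{\dd s}s.
\]
Integrating Proposition~\ref{prop:step} as before gives
\[
\E[F_\lambda(p')\mid\F_t]=F_\lambda(p)+\pi^2h\Big(F_\lambda(p)-\frac{\sum_jp_j\lambda_j\log\lambda_j}{\lambda\cdot p}\Big)+\tO_1(h^{6/5}).
\]
Up to $O(h^2)$, the main term equals $\alpha^{-1}F_{\lambda^\alpha}(p)$ with $\alpha=e^{-\pi^2h}$. As $\lambda^\alpha\in[1,2]^J$, we can iterate. For all $k\ge0$ and $t\ge t_*$,
\begin{equation}\label{eq:dual}
\E[F_\lambda(p(t+kT))\mid\F_t]=\alpha^{-1}F_{\lambda^\alpha}(p(t))+\tO_1(h^{1/5}/\alpha),\qquad\alpha=e^{-\pi^2kh}.
\end{equation}
For two colours, $F_{(z,1)}(p)+F_{(1,z)}(p)-\log z=\log(1+p_1p_2(z-1)^2/z)$. Using this with $z=2$ and $z=2^\alpha$, we deduce that
\begin{equation}\label{eq:het}
\E[(p_1p_2)(t_*+kT)]\le C\alpha+\tO(h^{1/5}/\alpha).
\end{equation}

\begin{proposition}\label{prop:fix}
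We have $\chi(t)\le2^{-\lfloor t/(CL^3\log L)\rfloor}$ for all $t\ge0$.
\end{proposition}
\begin{proof}
By the Markov property, it is enough to show that with probability $1-o(1)$, one colour disappears within the time $CL^3\log L$. Choose $k$ such that $\alpha$ is of order $h^{1/10}$, and let $t_1=t_*+kT=O(L^3\log L)$. By \eqref{eq:het}, with probability $1-o(1)$, $X_{t_1}$ is in equilibrium and some colour $j$ has $p_j(t_1)\le h^{1/15}$. Translate so that $m_{t_1}=0$.

Let $K=(\log L)^{2/3}$. We claim that with probability $1-o(1)$,
\begin{equation}\label{eq:line}
m_{t_1+s}>-K-Ks/L^3\qquad\text{for all }0\le s\le2L^3\log L.
\end{equation}
Consider the $O(h^{-1}\log L)$ times $t_1+iT$, $i\ge-1$, which cover this period. By \eqref{eq:moments}, the partial sums of the truncated increments of $m$ between them consist of a drift $h\kappa_1$ per step, an error which is uniformly $\tO_1(h^{1/5})$, and a martingale of variance $O(\log L)=o(K^2)$. Doob's inequality gives \eqref{eq:line} at these times, with $K/2$ in place of $K$. With probability $1-o(1)$, the system is in equilibrium at all of them. Lemma~\ref{lem:sharp} then shows that $m\ge m_{t_1+iT}-1$ during $[t_1+(i+1)T,t_1+(i+2)T]$. This proves the claim.

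It remains to show that the free descendants of colour $j$, killed at the line in \eqref{eq:line}, die out in the allotted time. Measure positions from this line, so that the drift is $-\nu$ with $\nu=\mu-K/L^3$. Let $k_i=2^i\log(1/h)/40$ and $I_i=(0,a-k_i)$. During stage $i\ge0$, which lasts for a time $L^3$, we also remove the particles at or above $a-k_i$. The last stage is the first one with $k_i\ge a/8$, so there are fewer than $2\log L$ stages. As $K=o(k_0)$, in stage $i$ we have
\[
\gamma\le K/L^3-\pi^2k_i/a^3\le-9k_i/L^3.
\]
Let $v_i$ be the mean, given $\F_{t_1}$, of the sum of $e^{x-a}(1+Lw_{I_i}(x))$ over the particles entering stage $i$. By \eqref{eq:change} and \eqref{eq:spread},
\[
v_0\le Ce^K(h^{1/15}+DL^{-1/2})\le e^{-2k_0}.
\]
If $v_i\le e^{-2k_i}$, then by \eqref{eq:first}, the sum of $(1+L)e^{x-a}$ at the end of stage $i$ has mean at most $Ce^{-9k_i}v_i\le e^{-10k_i}$. By induction, $v_i\le e^{-2k_i}$ for all stages. By Lemma~\ref{lem:strip}(i), the expected number of particles ever removed on the right is at most $C\sum_ie^{k_i}v_i=o(1)$. The expected number of particles left after the last stage is at most $e^{a-10a/8}=o(1)$.
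\end{proof}

Let $U=\lceil\ell^2/h\rceil T$, so that $U\sim\ell^2L^3$ and $\chi(U)\le e^{-\ell}$. Couple two systems by Lemma~\ref{lem:contract}, restarting the coupling at each multiple of $U$. Then $d_k=\osc(X'_{kU}-X_{kU})$ is non-increasing, and
\begin{equation}\label{eq:mix}
\E[d_k^n]\le e^{-\ell k}\,\E[d_0^n],\qquad n\ge1.
\end{equation}
The ordered configurations modulo translation form a complete space for the metric $\osc(x'-x)$. The contraction principle for the Wasserstein distance thus gives a stationary law on this space, and the coupling shows that it is unique. Letting $t\to\infty$ in Lemma~\ref{lem:diam} and using Fatou's lemma, we find that in the stationary system,
\begin{equation}\label{eq:stat}
\E[\osc(X_0)^n]\le CL^n,\qquad\E[|m_r-m_0|^n]\le C(L+r)^n.
\end{equation}

\subsection{Proof of Theorem \ref{th:gen}}

For $\alpha\in(0,1)$ and a probability vector $p$, let $Q_\alpha(p,\cdot)$ be the law of the probability vector proportional to $(p_j^{1/\alpha}S_j)_j$, where the $S_j$ are independent standard positive $\alpha$-stable variables. By stability, $Q_\alpha F_\lambda=\alpha^{-1}F_{\lambda^\alpha}$. The constants and the $F_\lambda$ span a dense subspace of the continuous functions on the simplex, since derivatives in $\lambda$ at a constant vector produce all monomials. Therefore \eqref{eq:dual} and Corollary~\ref{cor:slow} imply that for every continuous $G$,
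\begin{equation}\label{eq:Q}
\E[G(p(t+r))\mid\F_t]-Q_\alpha G(p(t))\to0\quad\text{in }L^1,\qquad\text{if }t\ge t_*\text{ and }e^{-\pi^2r/L^3}\to\alpha.
\end{equation}

Fix $s_\infty>s_1>\dots>s_k>s_{k+1}=0$, and let $t_i=t_N-s_iL^3/\pi^2$ and $\alpha_i=e^{-(s_i-s_{i+1})}$. Fix an alphabet of $A$ letters. At each time $t_i$ with $i\le k$, let every particle append an independent uniform letter to the word it has inherited. We regard the words as colours.

With probability $1-o(1)$, $X_{t_i}$ is in equilibrium for the old words. Put $m_{t_i}=0$. A particle at $x$ then contributes at most $C(a-x)e^{x-a}$ to $Z$, which is $o(1)$ by \eqref{eq:spread}. So the new letters split each $Z_j(t_i)$ into $A$ asymptotically equal parts. By Lemma~\ref{lem:stable} and Proposition~\ref{prop:eq}, these parts are asymptotically the frequencies of the new words at time $t_i+t_*$. From then on \eqref{eq:Q} applies. The word frequencies at time $t_N$ thus converge in law to the vector $p^*$ obtained from the trivial vector as follows: for $i=1,\dots,k$, split each entry into $A$ equal parts and apply $Q_{\alpha_i}$. Given $p^*$, the words of the sample are asymptotically independent with law $p^*$.

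We use two facts about $\Pi$ on $\mathbf N$, from \cite{Pit}. First, $\Pi(s)$ is the exchangeable partition whose frequencies are the normalised jumps on $[0,1]$ of a stable subordinator of index $e^{-s}$. Second, $\Pi(s+s')$ is obtained by merging the blocks of $\Pi(s)$ according to an independent copy of $\Pi(s')$. Hence, if the blocks of $\Pi(s_i)$ carry independent marks of law $p$, then the blocks of $\Pi(s_{i+1})$ inherit marks which are conditionally independent, with a common law drawn from $Q_{\alpha_i}(p,\cdot)$. Give independent uniform letters to the blocks of $\Pi(s_1),\dots,\Pi(s_k)$. By induction, the resulting words of $1,\dots,n$ have exactly the limit law found above.

In both models, the partition according to the $i$-th letter equals the $i$-th ancestral partition for all $i\le k$, except with probability at most $kn^2/A$. Letting $N\to\infty$ and then $A\to\infty$ proves the first statement. It also gives the convergence in law of $\pi^2\mathcal T_n/L^3$.

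For the moments, colour the particles by fair coins at a time $rL^3$ before the sampling. Two sampled particles have different colours with probability $\frac12\P(\mathcal T_2>rL^3)$. By \eqref{eq:het}, monotonicity in $r$ and Proposition~\ref{prop:fix},
\[
\P(\mathcal T_2>rL^3)\le\min\Big(Ce^{-\pi^2r}+\tO(h^{1/10}),\ 2^{1-\lfloor r/(C\log L)\rfloor}\Big).
\]
Hence every moment of $\mathcal T_2/L^3$ is bounded in $N$. The same holds for $\mathcal T_n$, which is a maximum over pairs.\qed

\subsection{Proof of Theorem \ref{th:cum}}

We first consider the stationary system. Let $\xi_k=m_{kU}-m_{(k-1)U}$, and write $\Cum(\cdot,\dots,\cdot)$ for joint cumulants.

\paragraph{Existence of the limits.}
Let $k_1\le\dots\le k_n$, and suppose that $k_{i+1}-k_i=g+1$ with $g\ge1$. At time $k_iU$, start a second system from an independent copy of $X_{k_iU}$, coupled with the first as in \eqref{eq:mix}. Its increments $\xi'_k$ are independent of $\F_{k_iU}$. Replacing $\xi_{k_{i+1}},\dots,\xi_{k_n}$ by their primed versions therefore makes the joint cumulant vanish. By Lemma~\ref{lem:contract}, $|\xi_k-\xi_k'|\le d_g$ for $k\ge k_{i+1}$. Multilinearity, H\"older's inequality, \eqref{eq:mix} and \eqref{eq:stat} now give
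\begin{equation}\label{eq:gap}
|\Cum(\xi_{k_1},\dots,\xi_{k_n})|\le L^Ce^{-\ell g/2}.
\end{equation}
It follows that
\[
\lim_{t\to\infty}\frac{\Cum_n(m_t-m_0)}t=\frac{K_n}U,\qquad K_n=\sum_{(k_1,\dots,k_n):\ \min_ik_i=1}\Cum(\xi_{k_1},\dots,\xi_{k_n}).
\]
Here a last incomplete block is treated like the others and contributes a bounded amount.

For a fixed initial configuration $x$, Lemma~\ref{lem:diam} shows that \eqref{eq:gap} still holds, with a constant depending on $x$ and $N$. Coupling with the stationary system shows that each joint cumulant tends to its stationary value when all indices are shifted to infinity. The limit is therefore the same. In particular, the fourth central moment of $m_t$ is $O(t^2)$. The Borel--Cantelli lemma and Lemma~\ref{lem:diam} give $m_t/t\to K_1/U$ almost surely.

\paragraph{Identification of the limits.}
Return to the stationary system. A tuple with $\min_ik_i=1$ and $\max_ik_i>n$ has a gap $g\ge1$. By \eqref{eq:gap} and stationarity,
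\begin{equation}\label{eq:Kn}
K_n=\Cum_n(m_{nU}-m_0)-\Cum_n(m_{(n-1)U}-m_0)+O(1/L).
\end{equation}
Let $e_r(k)=\E[(m_{kT}-m_0)^r]$ for $r\le n$ and $kT\le nU$. By stationarity, \eqref{eq:conf} and \eqref{eq:moments} hold at all times. Applying \eqref{eq:conf} on $\tO(1)$ consecutive intervals gives $|m_{kT}-m_0|=\tO(1)$ w.o.p. By \eqref{eq:stat}, the exceptional event and the event $\bar\Delta\ne\Delta$ are negligible in all moments. So \eqref{eq:moments} yields
\[
e_r(k+1)=e_r(k)+h\sum_{i=1}^r\binom ri\kappa_i\,e_{r-i}(k)+\tO(h^{6/5}).
\]
The moments $\E[\mathcal L_{kh}^r]$ satisfy the same recursion, and there are $\tO(1/h)$ steps. By induction on $r$, we get $e_r(k)=\E[\mathcal L_{kh}^r]+\tO(h^{1/5})$. Cumulants are polynomials in the moments, which are $\tO(1)$. Hence \eqref{eq:Kn} gives $K_n=\kappa_nU/L^3+\tO(h^{1/5})$, and therefore
\[
\frac{K_n}U=\frac{\kappa_n+\tO(L^{-1/1000})}{L^3}.
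\]
Since $M_t=m_t+\mu t$ and
\[
\mu=1-\frac{\pi^2}{2L^2}+\frac{3\pi^2\log L}{L^3}+\tO(L^{-4}),
\]
this proves \eqref{eq:speed} and \eqref{eq:cum}.\qed

\end{document}
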